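\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[The asymptotic dimension of a curve graph]{The asymptotic dimension of a curve graph is $3g-3+p$ in genus at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}

\DeclareMathOperator{\as}{asdim}
\DeclareMathOperator{\cdim}{capdim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\St}{St}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\G}{\Gamma}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}

\subjclass[2020]{57K20 (primary), 20F69, 54F45 (secondary)}

\begin{document}

\begin{abstract}
We show that the curve graph of a non-sporadic orientable surface of genus $g\le 3$ with $p$ punctures has asymptotic dimension exactly $3g-3+p$, and that its boundary, the space of ending laminations, has dimension $3g-4+p$. For all $g\ge 3$ we bound the asymptotic dimension by $4g-6+p$. This improves the bound of Bestvina and Bromberg and is smaller than the virtual cohomological dimension of the mapping class group.
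\end{abstract}

\maketitle

\section{Introduction}

A metric space has \emph{asymptotic dimension} at most $n$ if it has uniformly bounded covers of multiplicity at most $n+1$ with arbitrarily large Lebesgue number. For a hyperbolic group this invariant is one more than the dimension of the boundary, by Buyalo and Lebedeva \cite{BL}. If the group is torsion-free it therefore equals the cohomological dimension, by Bestvina and Mess \cite{BMess}. Both theorems rely on local compactness.

Let $S=S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures. We always assume $3g-3+p>1$. Its curve graph $X(S)$ is hyperbolic \cite{MM1} but not locally finite, and its boundary is the space $\EL(S)$ of ending laminations \cite{Kla}. Bell and Fujiwara \cite{BF} proved that $\as X(S)$ is finite and asked for its value. Webb \cite{Webb} gave a bound exponential in $g$ and $p$. The best previous bound is that of Bestvina and Bromberg \cite{BB}:
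\[
\as X(S_{g,p})\le 4g-3+p\quad(p>0),\qquad \as X(S_{g,0})\le 4g-4 .
\]
It is a metric strengthening of Gabai's bound on $\dim\EL(S)$ \cite{Gabai}. By work of Gabai and of Hensel and Przytycki \cite{HP}, it is sharp for punctured spheres. This also settles $S_{1,2}$ and $S_{2,0}$, whose curve graphs are those of $S_{0,5}$ and $S_{0,6}$. We know of no other case in which the value has been computed. Our main result is the following.

\begin{thm}\label{main}
Let $S=S_{g,p}$ with $3g-3+p>1$. Then
\[
3g-3+p\ \le\ \dim\EL(S)+1\ \le\ \as X(S)\ \le\ 3g-3+p+\max\{0,g-3\}.
\]
\end{thm}

\begin{cor}\label{exact}
If $g\le 3$, then $\as X(S_{g,p})=3g-3+p$ and $\dim\EL(S_{g,p})=3g-4+p$.
\end{cor}

The new part of Theorem \ref{main} is the last inequality; the lower bound is essentially Gabai's. For $g\ge 4$ the two ends differ by $g-3$, and we do not determine the exact value there.

Harer \cite{Harer} showed that, for $g\ge2$, $\vcd\Mod(S_{g,p})$ is $4g-4+p$ if $p>0$ and $4g-5$ if $p=0$. The case of hyperbolic groups suggests that $\dim\EL(S)+1$ should equal this number. So does Alexander duality between the curve complex and the filling laminations (compare the conjectures at the end of \cite{Gabai}). This turns out to be false.

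\begin{cor}\label{belowvcd}
If $g\ge 3$, or if $g=2$ and $p\ge 1$, then
\[\dim\EL(S)+1\le\as X(S)<\vcd\Mod(S).\]
\end{cor}

In the third section we give a condition under which the dimension of a space mapping to $X(S)$ bounds $\as X(S)$. It is a quantitative form of the comparison, familiar from \cite{BMess}, between the cohomology of a space and that of its boundary. In the fourth section we use it to show that adding a puncture raises the asymptotic dimension by at most one.

For a closed surface the same condition gives the bound $4g-5$. The fifth and sixth sections remove one more dimension when $g\ge 3$. The reason is that Broaddus's generator of the Steinberg module \cite{Br} is symmetric under a reflection of $S$, and so is the coboundary of an infinite cochain whose image in $X(S)$ is bounded. We prove Theorem \ref{main} in the seventh section and end with some questions.

\section{Preliminaries}

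Write $X=X(S)$ and $Z=\partial X$. Fix a base vertex $o$, put $|x|=d(o,x)$, and let $(\cdot|\cdot)$ be the Gromov product at $o$. Give $Z$ a visual metric. The graph $X$ is cobounded and contains a bi-infinite quasi-geodesic, so it is \emph{visual}: we can choose $\beta(x)\in Z$ for each $x\in X$ so that $|x|-(x|\beta(x))$ is uniformly bounded.

The \emph{capacity dimension} $\cdim Z$ is at most $k$ if there is $c>0$ such that, for all small $t$, $Z$ has an open cover of multiplicity at most $k+1$, mesh at most $t$ and Lebesgue number at least $ct$. Equivalently, there is $C$ such that for all small $t$ there is a $(C/t)$-Lipschitz map from $Z$ to a simplicial complex of dimension at most $k$, with its $\ell^1$ metric, under which the preimages of open vertex stars have diameter at most $t$. One may take the complex to be the nerve of the cover. We use the following known results.

\begin{thm}\label{known}
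\begin{enumerate}
\item {\rm(Buyalo \cite{Bu})} $\as X\le\cdim Z+1$.
\item {\rm(Bestvina--Bromberg \cite{BB})} $\cdim Z$ is finite, and $\as X(S_{0,p})\le p-3$.
\item {\rm(Gabai \cite{Gabai})} $Z$ is $(3g-5+p)$-connected.
\item {\rm(Bell--Dranishnikov \cite{BD})} Let $f\colon W\to W'$ be a Lipschitz map from a geodesic space. Suppose that for each $R$ the preimages of $R$-balls have asymptotic dimension at most $m$, uniformly. Then $\as W\le\as W'+m$.
\end{enumerate}
\end{thm}

For a metric space $M$, let $M_s$ be the simplicial complex whose simplices are the finite subsets of diameter at most $s$. We write $N(A;s)$ for the $s$-neighborhood of $A$. Chains and cochains are simplicial, oriented and integral. The \emph{mass} of a chain is its $\ell^1$ norm. For a cochain $u$, we write $|u|$ for the supremum norm and $\supp u$ for the set of vertices of the simplices on which $u\ne0$.

\section{Collar condition}

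We say that $Z$ has \emph{property $P_k$} if there is $B\ge1$ such that the following holds for all small $s$. For each $k$-cocycle $u$ on $Z_s$ with $|u|\le1$, there is a cochain $v$ on $Z_{s/B}$ with
\[
\delta v=u\ \text{ on }Z_{s/B},\qquad |v|\le B,\qquad \supp v\subset N(\supp u;s).
\]

\begin{lemma}\label{criterion}
Let $k\ge3$. If $\cdim Z\le k$ and $Z$ has property $P_k$, then $\cdim Z\le k-1$.
\end{lemma}

\begin{proof}
Let $f\colon Z\to L$ be a map at scale $t$ to a complex of dimension at most $k$, as in the definition. Let $L'$ be an iterated barycentric subdivision of $L$, the number of iterations depending only on $k$, such that each $k$-simplex $\sigma$ of $L$ contains a $k$-simplex $\tau_\sigma$ of $L'$ whose vertices and their neighbors are interior to $\sigma$.

Let $\phi(\xi)$ be a vertex of $L'$ with largest barycentric coordinate at $f(\xi)$. Put $s=ct$, with $c$ small and independent of $t$. If $\eta$ is within $s$ of $\xi$, then $\phi(\eta)$ is a vertex of the carrier of $f(\xi)$ in $L'$. So $\phi\colon Z_s\to L'$ is simplicial. Let $u_\sigma$ be the pullback of the cochain dual to $\tau_\sigma$, and let $v_\sigma$ be given by $P_k$. Then $\phi(\supp v_\sigma)$ is interior to $\sigma$.

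Let $f'\colon Z\to M$ be the map to a nerve of dimension at most $k$ at scale $s/2B$. Choosing a point in each member of the cover gives a simplicial map $M\to Z_{s/B}$. Pull $u_\sigma$ and $v_\sigma$ back to $M$, and let $\psi\colon M\to L'$ be the composite with $\phi$. Note that $\psi f'(\xi)$ lies in the carrier of $f(\xi)$.

On the $(k-1)$-skeleton of $\psi^{-1}(\sigma)$, compose $\psi$ with the radial projection to $\partial\sigma$ from the center of $\tau_\sigma$. The degree on the boundary of a $k$-simplex is the value of $u_\sigma=\delta v_\sigma$. Alter the map on each $(k-1)$-simplex, relative to its boundary, by the element of $\pi_{k-1}(\partial\sigma)=\mathbb Z$ given by $-v_\sigma$. All degrees become zero, so the map extends over $\psi^{-1}(\sigma)$. We make no change on $\psi^{-1}(\partial\sigma)$, where $v_\sigma=0$. These maps combine to a map $\psi'\colon M\to L^{(k-1)}$.

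Order the vertices of $L$ and of $M$. The problem solved on one simplex is determined by the images of its vertices and the values of $v_\sigma$ on its faces, so it belongs to a finite list independent of $t$. Fix a piecewise linear solution for each item of the list, first in dimension $k-1$ and then in dimension $k$. Then $\psi'$ is uniformly Lipschitz on simplices, and hence on $M$. So $\psi'f'$ is $(C'/t)$-Lipschitz. It sends $\xi$ into the carrier of $f(\xi)$ in $L$, so preimages of open stars still have diameter at most $t$.
\end{proof}

Let $V$ be a metric space with a coarsely Lipschitz map $\pi\colon V\to X$. We apply $|\cdot|$, $(\cdot|\cdot)$ and $\beta$ to points of $V$ through $\pi$. We say that $V$ \emph{has collars} if there is $K$ with the following property. For each $\ell$ there are $t_0,\Lambda\ge0$ such that for every $r\ge0$ there are a set $H\subset V$ and maps $x_0,\dots,x_{t_0}\colon Z\to V$ satisfying
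\begin{itemize}
\item[(C1)] $(x_t(\xi)|\xi)\ge r-K$;
\item[(C2)] $d(x_t(\xi),x_{t'}(\eta))\le K$ whenever $|t-t'|\le1$ and $(\xi|\eta)\ge r+\Lambda$;
\item[(C3)] $x_0(\xi)\in H$ and $d(x_{t_0}(\xi),H)\ge2\ell$.
\end{itemize}

A \emph{model} for $V$ is a simplicial complex $E$ with two further pieces of data. The first is a map $E^{(0)}\to V$ under which simplices have uniformly bounded diameter; we use it to regard vertices of $E$ as points of $V$. The second is an augmentation-preserving chain map $\theta\colon C_*(V_K)\to C_*(E)$ such that, in each dimension, $\theta(\sigma)$ has bounded mass and lies within bounded distance of $\sigma$.

Let $\sR$ be the complex of finite subsets of $Z$ with pairwise Gromov products at least $r+\Lambda$. Order its vertices. By (C2), $x_t$ and $x_{t+1}$ are contiguous simplicial maps $\sR\to V_K$. Summing their prism operators over $t$ and applying $\theta$, we get an operator $P$ with
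\[
\partial P+P\partial=\theta x_{t_0}-\theta x_0 .
\]
The $t$-th term of $P\sigma$ has bounded mass, lies near $x_t(\sigma)$, and vanishes if $x_t=x_{t+1}$ on $\sigma$.

Choose $r(s)$ so that $(\xi|\eta)\ge r(s)$ forces the visual distance to be at most $s/4$, and so that $r(s)$ corresponds to a visual distance comparable to $s$. Then $Z_{s/B}\subset\sR$ for a constant $B$ depending only on $r+\Lambda-r(s)$.

\begin{lemma}\label{collar}
Suppose that $V$ has collars and a model $E$, and let $k\ge1$. There is $c$ with the following property. Let $u$ be a $k$-cocycle on $Z_s$ with $|u|\le1$, and let $\ell\ge c$ and $r\ge r(s)+c$. Then
\[
u=\delta v_0-y\circ P\quad\text{on }\sR,
\]
where
\begin{enumerate}
\item $y$ is a $(k+1)$-cochain on $E$ with $|y|\le k+2$, and each $x\in\supp y$ satisfies $|d(x,H)-\ell|\le c$ and $\beta(x)\in N(\supp u;s/4)$;
\item $\supp v_0\subset N(\supp u;s)$, and $|v_0|$ is bounded in terms of $\ell$.
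\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be a simplex of $\sR$ of dimension at most $k$ and let $\xi\in\sigma$. By (C1) there is a constant $c_1$ such that $(x|\xi)\ge r-c_1$ for every vertex $x$ of $\theta x_t\tau$ or $P\tau$, where $\tau$ is any face of $\sigma$. Let $E'\subset E$ be spanned by the vertices with $|x|\ge r-c_1$. If $c$ is large, then $\beta(x)$ is within $s/4$ of $\xi$ for the vertices $x$ just described, and $\beta$ sends simplices of $E'$ to sets of diameter at most $s/4$. In particular $\beta^*u$ is a cocycle on $E'$.

Let $w$ agree with $\beta^*u$ on the simplices with a vertex in $N(H;\ell)$ and vanish on the others. Let $y=\delta w$ on $E'$, extended by zero to $E$. Then (1) holds. For large $c$, (C3) gives $w(\theta x_{t_0}\sigma)=0$ and $w(\theta x_0\sigma)=u(\beta\theta x_0\sigma)$. Hence
\[
-u(\beta\theta x_0\sigma)=y(P\sigma)+w(P\partial\sigma).
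\]
Define $J\sigma$ inductively as the cone on the cycle $\beta\theta x_0\sigma-\sigma-J\partial\sigma$ from the first vertex of $\sigma$. It has bounded mass, and its vertices are within $s/4$ of every vertex of $\sigma$. Since $u$ is a cocycle, $u(\beta\theta x_0\sigma)=u(\sigma)+u(J\partial\sigma)$. So $v_0=-w\circ P-u\circ J$ is as required.
\end{proof}

\begin{thm}\label{general}
If $V$ has collars and a model of dimension at most $d$, where $d\ge3$, then $\cdim Z\le d-1$ and $\as X\le d$.
\end{thm}

\begin{proof}
For $k\ge d$ the cochain $y$ of Lemma \ref{collar} is zero, so $Z$ has property $P_k$. Since $\cdim Z$ is finite, we may apply Lemma \ref{criterion} repeatedly, and then Theorem \ref{known}(1).
\end{proof}

\section{Adding a puncture}

Let $S'$ be obtained from $S$ by adding a puncture. The \emph{surviving curve graph} $W\subset X(S')$ is spanned by the curves that remain essential in $S$. We give it its own path metric $d_W$. Forgetting the puncture defines a simplicial map $\Pi\colon W\to X(S)$.

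We use the description of $\Pi$ due to Kent, Leininger and Schleimer \cite{KLS}. Fix a hyperbolic metric on $S$. The vertices over a curve $a$ are the pairs $(a,R)$, where $R$ is a complementary region of the lifts of $a$ to $\mathbb H^2$. The fiber over $a$ is the tree $T_a$ dual to these lifts. The regions of adjacent vertices of $W$ have intersecting closures. A point $x\in\mathbb H^2$ on no lift of a simple closed geodesic defines a simplicial section of $\Pi$, which assigns to each curve the region containing $x$.

\begin{lemma}\label{fiber}
$\as W\le\as X(S)+1$.
\end{lemma}

\begin{proof}
The sections show that $\Pi^{-1}(N(a;R))\subset N(T_a;R+1)$. By Theorem \ref{known}(4), it suffices to show that the spaces $(T_a,d_W)$ have asymptotic dimension at most $1$, uniformly.

\noindent{\bf Claim:} If $v,v'\in T_a$ and $d_W(v,v')\le s$, then every vertex of the segment $[v,v']$ of $T_a$ is within $2s$ of $v$.

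Let $(a_i,R_i)$ be the vertices of a $W$-geodesic from $v$ to $v'$, and let $(a,U)\in[v,v']$. The union of the closures of the $R_i$ is connected, so some $R_i$ meets $U$. Use a generic point of $R_i\cap U$ to lift a path of length at most $s$ from $a_i$ to $a$. The lift joins $(a_i,R_i)$ to $(a,U)$, which proves the claim.

Fix an integer $s\ge1$ and a root of $T_a$. On each segment issuing from the root define checkpoints: $c_0$ is the root, and $c_{j+1}$ is the first vertex after $c_j$ at $d_W$-distance $4s+1$ from $c_j$. Label a vertex $v$ by the next-to-last checkpoint of $[c_0,v]$, or by $c_0$ if there is only one. Each vertex is within $8s+2$ of its label.

Suppose $d_W(v,v')\le s$, and let $c_j$ be the last checkpoint common to $[c_0,v]$ and $[c_0,v']$. By the claim, each of these segments has at most one further checkpoint. So both labels lie in $\{c_{j-1},c_j\}$. Color labels by the parity of their index. Then vertices with different labels of the same color are more than $s$ apart, as required.
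\end{proof}

\begin{thm}\label{puncture}
If $\as X(S_{g,p})\le d$, where $d\ge2$, then $\as X(S_{g,p+1})\le d+1$.
\end{thm}

\begin{proof}
If $p=0$ then $W=X(S')$ and we are done. Otherwise we apply Theorem \ref{general} to the inclusion $W\to X=X(S')$, with $o\in W$.

The graph $W$ is hyperbolic, by G\"ultepe, Leininger and Pho-On \cite{GLP}. A curve that does not survive bounds a twice-punctured disk containing the new puncture. Its link lies in $W$ and is mapped isomorphically onto $X(S)$ by $\Pi$, so the link is isometrically embedded in $W$. Thus $X$ is obtained from $W$ by coning off uniformly quasiconvex subgraphs. By \cite[Proposition 2.6]{KR}, a geodesic of $W$ is uniformly Hausdorff close in $X$ to a geodesic of $X$ with the same endpoints. Below, $C$ denotes constants depending only on $S$.

Given $\ell$ and $r$, let $H$ be the union of the $W$-geodesics from $o$ to the vertices with $|x|\le r$. It is uniformly quasiconvex in $W$, and $|x|\le r+C$ on $H$. Let $t_0=\lceil2\ell\rceil$ and let $\Lambda$ be much larger. Choose $q(\xi)\in W$ with $(q(\xi)|\xi)\ge r+\Lambda$. Let $t\mapsto x_t(\xi)$ be a shortest path in $W$ from $H$ to $q(\xi)$. Then (C3) holds. This path stays close to a geodesic from $o$ to $q(\xi)$, and $|x_t(\xi)|>r$ for $t\ge1$. This gives (C1). If $(\xi|\eta)\ge r+\Lambda$, then $|x|\ge r+\Lambda-C$ along a $W$-geodesic from $q(\xi)$ to $q(\eta)$. That geodesic is therefore at distance at least $\Lambda-2C$ from $H$, and (C2) follows from the hyperbolicity of $W$.

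By Lemma \ref{fiber}, $W$ has a uniformly bounded cover of multiplicity at most $d+2$ such that every set of diameter at most $K$ lies in some member. Let $E$ be its nerve, and place each vertex in the corresponding member. Choosing a member that contains each simplex of $W_K$ defines a simplicial map from the barycentric subdivision of $W_K$ to $E$. So $E$ is a model of dimension at most $d+1$.
\end{proof}

\section{Steinberg module}

In this section and the next, $S$ is closed of genus $g\ge3$. Let $C(S)$ be the curve complex. The \emph{Steinberg module} is $\St=H_{2g-2}(C(S))$.

For a finite nonempty set $I$ of curves, let $C_I\subset C(S)$ be spanned by the curves that have intersection number zero with every member of $I$. The set $I$ \emph{fills} if $C_I$ is empty. Otherwise $C_I$ is a cone, with apex any essential boundary curve of the subsurface filled by $I$. The non-filling sets form a simplicial complex. Up to homotopy, there is a unique map from its barycentric subdivision to $C(S)$ that sends each simplex $I_0\subset\dots\subset I_j$ into $C_{I_0}$.

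Let $A$ be a set of $2g$ curves with no filling proper subset. The boundary of the simplex on $A$ then defines a class $[A]\in\St$, up to sign, and $[A]=0$ if $A$ does not fill. If $B$ is a set of $2g+1$ curves, no $2g-1$ of which fill, then
\begin{equation}\label{relation}
\sum_{b\in B}\pm[B\setminus\{b\}]=0 .
\end{equation}
A \emph{chain} is a sequence of curves in which consecutive curves meet once and all other pairs are disjoint.

\begin{thm}[Broaddus {\cite[Theorem 4.2]{Br}}]\label{broaddus}
The classes $[A]$ of chains of $2g$ curves generate $\St$.
\end{thm}

Broaddus describes his generator by $2g$ based loops, each crossing only its neighbors at the base point. The associated sphere is mapped to $C(S)$ by sending a proper subset $I$ of the loops to the boundary of the subsurface that it fills. That boundary lies in $C_I$, so his class is $\pm[A]$.

By a \emph{reflection} we mean an orientation-reversing involution $\iota$ of $S$ whose fixed set consists of $g+1$ curves $c_0,\dots,c_g$, its \emph{ovals}. They cut $S$ into two planar \emph{halves} $F$ and $F'$. Collapsing the boundary curves of $F$ gives a sphere $\Sigma$ with marked points $p_0,\dots,p_g$. An \emph{arc} always joins two distinct marked points. Its double $Da$ is a curve in $S$ that crosses two ovals, once each.

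For $2\le k\le g$, a \emph{$k$-tree} is a tree embedded in $\Sigma\setminus\{p_0\}$ with vertex set $\{p_1,\dots,p_k\}$, up to isotopy fixing $p_0,\dots,p_k$. A \emph{triangle} is a graph obtained from a $k$-tree by adding one edge so as to create a three-sided face not containing $p_0$. It has three spanning trees. For a $g$-tree $T$, choose an arc $\alpha$ from $p_0$ to $T$ with interior disjoint from $T$, and put
\[
[T]=[\{c_1,\dots,c_g\}\cup DT\cup\{D\alpha\}].
\]

\begin{lemma}\label{triangle}
The class $[T]$ is defined and, up to sign, independent of $\alpha$. The spanning trees of a triangle satisfy $[T_1]\pm[T_2]\pm[T_3]=0$.
\end{lemma}

\begin{proof}
Let $G$ be either $T$ together with two different such arcs from $p_0$, or a triangle together with one. Put $B=\{c_1,\dots,c_g\}\cup DG$. A subset of $B$ fails to fill in each of the following cases.
\begin{itemize}
\item It omits some $c_i$. Then $p_0$ and $p_i$ are joined by an arc in a face of $G$, and the double of this arc misses the subset.
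\item It omits the doubles of all the arcs at $p_0$. Then $c_0$ misses it.
\item It contains $c_1,\dots,c_g$, but its edges not ending at $p_0$ fail to connect $p_1,\dots,p_g$. Then the union of its curves is disconnected.
\end{itemize}
These cases include all subsets of size $2g-1$. They also include all subsets of size $2g$ except the two, respectively three, that occur in the statement. Now apply \eqref{relation}.
\end{proof}

A \emph{$k$-path} is a $k$-tree homeomorphic to an interval. Joining its ends to $p_0$ gives its \emph{circle}, whose $k+1$ edges we call \emph{seams}. A \emph{diagonal} is an arc that lies in one of the two complementary disks and is not isotopic to a seam. If $T$ is a $g$-path, we may take $\alpha$ to be a seam, and then $[T]$ is the class of a chain. Any two chains of $2g$ curves differ by a homeomorphism, so every chain arises in this way from some reflection.

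The two alternating families of curves in a chain play symmetric roles. More precisely, the reflection of $\Sigma$ in the circle of a $g$-path $T$ doubles to a reflection $\iota_T$ of $S$. Its ovals are the doubled seams, and $c_0,\dots,c_g$ are the doubled seams of a circle for $\iota_T$. So $\pm[T]$ is also the class of a $g$-path for $\iota_T$.

Call a set of $k$-trees \emph{closed} if, whenever it contains two spanning trees of a triangle, it contains the third. Let $k\ge3$ and let $T$ be a $(k-1)$-path. The lifts of its circle tile the universal cover of $\Sigma\setminus\{p_0,\dots,p_{k-1}\}$ by ideal $k$-gons, and the dual graph is a tree. By the Birman exact sequence, placing $p_k$ on an edge $\lambda$ of the tiling gives a $k$-path $T_\lambda$, and different edges give different paths. Every $k$-path arises in this way from some $T$.

\begin{lemma}\label{tile}
Suppose that a closed set contains $T_\lambda$ for all but one side $\lambda$ of a tile. Then it contains $T_\lambda$ for the last side. It also contains each tree obtained by placing $p_k$ in the tile and joining it to a corner other than $p_0$. If $k=g$, then $\sum_\lambda\pm[T_\lambda]=0$, the sum being over the sides of any tile.
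\end{lemma}

\begin{proof}
Let the corners be $p_0,v_1,\dots,v_{k-1}$ in order, and let $U_i$ be the tree in which $p_k$ is joined to $v_i$. Then $U_1$ and $U_{k-1}$ are the paths of the two sides at $p_0$. For $1\le i\le k-2$, the trees $U_i$, $U_{i+1}$ and the path of the side $v_iv_{i+1}$ are the spanning trees of a triangle. The first two assertions follow by working along these triangles from the ends. The last follows from Lemma \ref{triangle}.
\end{proof}

Given a finite set $\sA$ of arcs, call a path \emph{clean} if no member of $\sA$ is a diagonal of its circle. A reduction of planar arc systems to paths appears in \cite{BBM}. We need a reduction to clean paths.

\begin{lemma}\label{clean}
Let $k\ge3$ and let $\sA$ be a finite set of arcs in $(\Sigma,p_0,\dots,p_k)$. If a closed set $\sT$ contains all but finitely many clean $k$-paths, then it contains every $k$-tree.
\end{lemma}

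\begin{proof}
Let $\sT'$ be the set of $(k-1)$-trees $T$ such that $\sT$ contains every $k$-tree obtained by attaching $p_k$ as a leaf to a representative of $T$. Let $\sA'$ consist of the arcs of $\sA$ that do not end at $p_k$, with $p_k$ forgotten.

\noindent{\bf Claim:} (1) $\sT'$ is closed; and (2) $\sT'$ contains every $(k-1)$-path that is clean for $\sA'$.

For (1), let $T$ be a spanning tree of a triangle whose other two spanning trees are in $\sT'$. Then $T$ contains two sides of the triangular face, which meet at a vertex $v$. Attach $p_k$ to $T$ by a short edge. Unless this edge lies in the corner of the face at $v$, we can draw the third side close to the other two and obtain a triangle of $k$-trees. So the new tree is in $\sT$.

For the remaining corner, let $vv'$ be one of the two sides, and let $U$ be $T$ with $p_k$ inserted in $vv'$. The tree $U$ forms a triangle with the two trees in which $p_k$ is attached at $v$ and at $v'$ on the outer side of $vv'$. Hence $U\in\sT$. It also forms a triangle with the two analogous trees on the inner side. The one attached at $v'$ is in $\sT$, and therefore so is the one attached at $v$.

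For (2), let $T$ be such a path. By Lemma \ref{tile} it suffices to show that $T_\lambda\in\sT$ for all $\lambda$. If not, the same lemma gives a bi-infinite line in the dual tree that crosses only edges with $T_\lambda\notin\sT$. All but finitely many of these paths have a diagonal in $\sA$. We get a contradiction by showing that each $a\in\sA$ is a diagonal for at most two of them.

Suppose that $a$ is a diagonal for $T_\lambda$. If $a$ ends at $p_k$, it determines an ideal vertex of the tiling, and $\lambda$ lies in the boundary of the union of the tiles at that vertex. Otherwise $a$ projects to an arc $a'\in\sA'$ and determines a complementary region of the lifts of $a'$. Since $T$ is clean, $a'$ is a seam. Its ends are not adjacent on the circle of $T_\lambda$, so $\lambda$ is a lift of $a'$, and it lies in the boundary of that region. In both cases $\lambda$ is a boundary edge of a convex union of tiles that depends only on $a$. A line in the dual tree crosses at most two such edges. This proves the claim.

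It follows that $\sT'$ contains every $(k-1)$-tree. For $k=3$ this is because the only $2$-tree is clean, and for $k>3$ it holds by induction. So $\sT$ contains all trees in which $p_k$ is a leaf. If $p_k$ has larger degree, two consecutive edges at $p_k$ are sides of a triangle whose other two spanning trees have smaller degree at $p_k$. Induction on the degree finishes the proof.
\end{proof}

\begin{prop}\label{transverse}
Let $\mathcal Y$ be a finite set of curves. Then $\St$ is generated by the classes of $g$-paths for those reflections whose halves contain no member of $\mathcal Y$ as a non-peripheral curve.
\end{prop}

\begin{proof}
By Theorem \ref{broaddus} it suffices to express in this way the classes of trees for a given reflection $\iota$. Realize all curves as geodesics in an $\iota$-invariant hyperbolic metric. Let $\sA$ consist of the components of $c\cap F$ and $\iota(c\cap F')$, for $c\in\mathcal Y$, that join distinct ovals. By Lemmas \ref{triangle} and \ref{clean}, the class of any tree is an integral combination of classes of clean paths $T$ having at least one seam outside $\sA$. We show that $\iota_T$ has the required property for such $T$.

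Suppose that $c\in\mathcal Y$ is non-peripheral in a half of $\iota_T$. The ovals of $\iota$ cut this half into two polygons. So they cut $c$ into arcs, each of which gives a member of $\sA$ that is a seam or a diagonal. Since $T$ is clean, all are seams. If two consecutive arcs gave the same seam, the simple curve $c$ would be the double of that seam, which is peripheral. Hence consecutive arcs run along consecutive seams, and $c$ goes around the whole circle. Then every seam is in $\sA$, a contradiction.
\end{proof}

\section{Closed surfaces}

Put $n=4g-5$, and let $\G<\Mod(S)$ be torsion-free of finite index. Then $\G$ has a finite classifying space and is a duality group of dimension $n$ with dualizing module $\St$ \cite{Harer,Iv}. By \cite[VIII.7]{Brown}, it acts freely and cocompactly on a contractible simplicial complex $E$ of dimension $n$, and
\[
H^n_c(E)\cong\St
\]
as $\G$-modules. Let $V$ be the vertex set of $E$ with the edge-path metric. By filling cycles one dimension at a time, we get a chain map $\theta$ from the full simplex on $V$ to $E$. By cocompactness, we may arrange that the mass of $\theta(\sigma)$ and its distance from $\sigma$ are bounded in terms of the dimension and diameter of $\sigma$. So $E$ is a model for $V$, for any $K$.

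Assign complete markings of $S$ to the points of $V$ equivariantly. A \emph{domain} $Y$ is a connected essential subsurface other than a pair of pants; annuli and $S$ itself are allowed. We have subsurface projections $\pi_Y$ and distances $d_Y$ on $V$, and we take $\pi=\pi_S$. Fix $x_*\in V$ and take $o=\pi(x_*)$. For a half $F$ of a reflection, the notation $Y\subset F$ excludes the annuli around the ovals. For $A\subset V$, let $A_Y$ be the union of the geodesics joining points of $\pi_Y(A)$. We say that $x$ is \emph{between} $x'$ and $x''$ if $\pi_Y(x)$ is uniformly close to $\{x',x''\}_Y$ for all $Y$.

We need the following facts. Their constants depend only on $S$ and the choices just made.
\begin{itemize}
\item[(M1)] The distance $d(x,x')$ is bounded in terms of $\sup_Yd_Y(x,x')$, and conversely. This is part of the distance formula \cite{MM2}.
\item[(M2)] If $Y\ne S$, a geodesic of $X$ all of whose vertices cut $Y$ has bounded image under $\pi_Y$ \cite{MM2}.
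\item[(M3)] If $Y$ and $Y'$ are neither disjoint nor nested, then for every $x$ one of $d_Y(x,\partial Y')$ and $d_{Y'}(x,\partial Y)$ is bounded \cite{Beh}.
\item[(M4)] For every nonempty $A\subset V$ there is a \emph{gate map} $G_A\colon V\to V$ such that, for all $Y$, $\pi_Y(G_Ax)$ is close to a point of $A_Y$ nearest to $\pi_Y(x)$ \cite[Sections 5 and 6]{BHS}.
\item[(M5)] Given a reflection and $x,x'\in V$, there is a marking containing the ovals whose projections are close to those of $x$ on the domains in $F$ and the annuli around the ovals, and close to those of $x'$ on the domains in $F'$ \cite[Section 2]{BM}.
\item[(M6)] Any $x,x'\in V$ are joined by a \emph{combing line} $\mathbb N\to V$, which is a uniform quasi-geodesic until it reaches $x'$ and is constant afterwards. Its points are between $x$ and $x'$. A bounded change of endpoints moves the point at time $t$ a bounded amount, uniformly in $t$ \cite{DMS}.
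\end{itemize}

Call $x\in V$ \emph{$D$-symmetric} for a reflection $\iota$ if its marking meets the ovals at most $D$ times and is moved at most $D$ by $\iota$. For $D$-symmetric points $x$ and $x'$ we have:
\begin{itemize}
\item[(S1)] $d_Y(x,x')$ is bounded in terms of $D$, unless $Y\subset F$ or $Y\subset F'$;
\item[(S2)] $d(x,x')$ is bounded in terms of $D$ and $\sup_{Y\subset F}d_Y(x,x')$, and likewise with $F'$.
\end{itemize}
Indeed, if an oval cuts $Y$, both projections are close to the projection of that oval. If $Y$ is the annulus around an oval, then $\iota$ exchanges the two ends of its curve graph, so the points that it moves a bounded amount form a bounded set. This gives (S1). Since $d_{\iota Y}(x,x')$ is close to $d_Y(x,x')$, (S2) follows from (S1) and (M1).

\begin{lemma}\label{halftree}
Let $z$ be a finitely supported $n$-cochain on $E$ representing the class of a $g$-path for $\iota$. Then $z=\delta v$, where $v$ is bounded and, for some $D$, all points of $\supp v$ are $D$-symmetric for $\iota$.
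\end{lemma}

\begin{proof}
Write the path as $T_{\lambda_0}$ for an edge $\lambda_0$ of a tiling as in Lemma \ref{tile}, with $k=g\ge3$. Doubling embeds the point-pushing group of $p_g$ in $\Mod(S)$. Let $Q$ be its intersection with $\G$. It commutes with $\iota$, fixes the ovals, and acts freely on the tiles and on the edges, with finitely many orbits.

Choose finitely supported cochains $z_\lambda$ representing $\pm[T_\lambda]$, equivariantly under $Q$ and with $z_{\lambda_0}=z$. By Lemma \ref{tile} we can choose for each tile $\Delta$, again equivariantly, a finitely supported $v_\Delta$ with $\delta v_\Delta=\sum_{\lambda\subset\Delta}\pm z_\lambda$. Let $v=\sum\pm v_\Delta$, the sum being over the tiles on one side of $\lambda_0$. Since the dual graph is a tree, the signs can be chosen so that $\delta v=z$. The sum is locally finite and bounded because $Q$ acts freely on $E$. Its support lies in finitely many $Q$-orbits, so it is $D$-symmetric for some $D$.
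\end{proof}

We will add up infinitely many such primitives. To control their overlaps, we choose the reflections so that their halves see little of the way back to $x_*$. For an $n$-simplex $e$ of $E$, let $e^*$ be the dual cochain. In distances, $e$ stands for any of its vertices.

\begin{lemma}\label{pinned}
There is $D$ such that every $e^*$ is a sum of at most $D$ cochains $\delta v$, each of which comes with a reflection satisfying the following.
\begin{enumerate}
\item $|v|\le D$ and $\supp\delta v\subset N(e;D)$.
\item The vertices of $e$ and the points of $\supp v$ are $D$-symmetric.
\item $d_Y(e,x_*)\le D$ whenever $Y\subset F$ or $Y\subset F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By cocompactness, it suffices to fix $e$ and find $D$ that works with every $x\in V$ in place of $x_*$. Suppose that $D=m$ fails for $x_m$. Pass to a subsequence so that, for each domain $Y$, the sequence $d_Y(e,x_m)$ is bounded or tends to infinity. In the second case call $Y$ \emph{active}. By (M3), active domains are pairwise disjoint or nested, so there are finitely many. Let $\mathcal Y$ contain the core of each active annulus and a non-peripheral curve from each other active domain.

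By Proposition \ref{transverse} and Lemma \ref{halftree}, $e^*$ is a finite sum of cochains $\delta v$ whose reflections have no active domain in either half. Conditions (1) and (2) hold for all large $D$. So, after passing to a subsequence, some half $F$ of one of these reflections has $\sup_{Y\subset F}d_Y(e,x_m)\to\infty$.

The markings of $F$ induced by $x_m$, as in (M5), then leave every finite set. So they contain base curves or transversals $\gamma_m$ whose lengths tend to infinity in a fixed cusped metric on $F$. Pass to a Hausdorff limit of the $\gamma_m$ and take a minimal sublamination $\mu$. If $\mu$ is a closed curve, some leaf of the limit spirals onto it, so the annulus around $\mu$ is active. Otherwise $\mu$ fills a domain $Y\subset F$. The projections of the $\gamma_m$ to $Y$ are then unbounded, by the argument of Kobayashi and Luo used in \cite{MM1} to show that curve graphs have infinite diameter. In both cases $F$ contains an active domain, a contradiction.
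\end{proof}

\begin{thm}\label{closed}
If $S$ is closed of genus $g\ge3$, then $\cdim Z\le4g-7$ and $\as X(S)\le4g-6$.
\end{thm}

\begin{proof}
Throughout, $C$ denotes constants independent of $\ell$ and $r$.

\smallskip\noindent{\bf Step 1: $V$ has collars.}
Let $A=\{x\in V:|x|\le r\}$ and $G_r=G_A$. If $|x|\ge r$, then $\pi(G_rx)$ is close to the point at distance $r$ from $o$ on a geodesic to $\pi(x)$. We claim that
\begin{equation}\label{contract}
(x|x')\ge r+C\quad\Longrightarrow\quad d(G_rx,G_rx')\le C .
\end{equation}
By (M1) it suffices to check this in each domain $Y$. For $Y=S$ it follows from hyperbolicity. If $d(o,\partial Y)>r+2$, then $A_Y$ is bounded by (M2). For the remaining $Y$, (M2) bounds $d_Y(x,x')$. This proves \eqref{contract}.

Put $h(x)=\sup_Yd(\pi_Y(x),A_Y)$ and $H=G_r(V)$. By (M1) and (M4), each of $h(x)$ and $d(x,H)$ is bounded in terms of the other.

Given $\ell$, we will choose $t_0$, then $\Lambda'$ much larger than $t_0$, and put $\Lambda=\Lambda'+C$. For $\xi\in Z$ choose $x\in V$ with $(x|\xi)\ge r+\Lambda$, and put
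\[
q(\xi)=G_{r+\Lambda'}(x),\qquad a(\xi)=G_r(q(\xi)).
\]
Let $t\mapsto x_t(\xi)$ be the combing line from $a(\xi)$ to $q(\xi)$, and put $b(\xi)=x_{t_0}(\xi)$. Condition (C2) follows from \eqref{contract} and (M6). Every $x$ between $a(\xi)$ and $q(\xi)$ satisfies $(x|\xi)\ge r-C$, which gives (C1). By (M4), such an $x$ also satisfies
\begin{equation}\label{leave}
d_Y(x,a(\xi))\le d(\pi_Y(x),A_Y)+C\quad\text{for all }Y.
\end{equation}
If $x$ is between $b(\xi)$ and $q(\xi)$, then $d_Y(x,a(\xi))\ge d_Y(b(\xi),a(\xi))-C$ for all $Y$. So $h(x)$ is large when $t_0$ is large. Choose $t_0$ so that all such $x$ are at distance at least $2\ell$ from $H$. This gives (C3). By Theorem \ref{general}, $\cdim Z\le n-1$.

\smallskip\noindent{\bf Step 2: $Z$ has property $P_{n-1}$.}
Let $u$ be an $(n-1)$-cocycle on $Z_s$ with $|u|\le1$. Apply Lemma \ref{collar} to the collars above, with $\ell$ and $r-r(s)$ large constants, to get $u=\delta v_0-y\circ P$. By Lemma \ref{pinned},
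\[
y=\sum_ey(e)\,e^*=\sum_i\delta v_i .
\]
Here the $v_i$ are uniformly bounded. Each comes with a reflection, with halves $F_i$ and $F_i'$, and with a simplex $e_i$ on which $y\ne0$. Each simplex occurs at most $D$ times.

For each $i$ we continue the path from $b(\xi)$ to $q(\xi)$ in two legs, one for each half. By (M5) there is a point, close to a marking containing the ovals, that projects like $q(\xi)$ to the domains in $F_i$ and the annuli around the ovals, and like $b(\xi)$ to the domains in $F_i'$. Let $m_i(\xi)$ be its image under the gate map of $\{b(\xi),q(\xi)\}$. The two legs are the combing lines from $b(\xi)$ to $m_i(\xi)$ and from $m_i(\xi)$ to $q(\xi)$. Both lie between $b(\xi)$ and $q(\xi)$. On the first leg the projections to domains in $F_i'$ are coarsely constant. On the second leg the projections to domains in $F_i$ are coarsely constant.

By (M1) and (M6), the legs satisfy (C2) with a uniform constant. Adding their prism operators to $P$, we get an operator $P_i$ with
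\[
\partial P_i+P_i\partial=\theta q-\theta a .
\]

\noindent{\bf Claim:} If $\ell$ and then $\Lambda'$ are large enough, the following hold for simplices $\sigma$ of $\sR$ of the appropriate dimensions.
\begin{enumerate}
\item $v_i(\theta a\sigma)=v_i(\theta q\sigma)=0$, and $\delta v_i(P_i\sigma)=\delta v_i(P\sigma)$.
\item $|v_i(P_i\sigma)|$ is bounded in terms of $\ell$.
\item For each $\sigma$, the number of $i$ with $v_i(P_i\sigma)\ne0$ is bounded in terms of $\ell$. It is zero unless $\sigma\subset N(\supp u;s)$.
\end{enumerate}

For (1), let $x\in\supp v_i$. On domains in $F_i$ or $F_i'$ the projection of $e_i$ is close to that of $x_*\in A$. On all other domains it is close to that of $x$, by (S1). So $h(e_i)\le h(x)+C$. Since $d(e_i,H)\ge\ell-C$, the support of $v_i$ is far from $H$ when $\ell$ is large, and so $v_i(\theta a\sigma)=0$. Next, $|x|-r$ is bounded above in terms of $\ell$, while $|q(\xi)|\ge r+\Lambda'-C$. So $v_i(\theta q\sigma)=0$ when $\Lambda'$ is large. Finally, $\delta v_i$ is supported in $N(H;\ell+C)$, while the two legs stay at distance at least $2\ell$ from $H$.

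For (2), note that the mass of $P\sigma$ is bounded in terms of $\ell$. By (S2), the points of $\supp v_i$ that lie near a given leg form a set of bounded diameter. A leg is a quasi-geodesic until it becomes constant. Hence only boundedly many nonzero prisms of the legs meet $\supp v_i$.

For (3), suppose $v_i(P_i\sigma)\ne0$ and let $\xi\in\sigma$. Then some $x\in\supp v_i$ is close to a point between $a(\xi)$ and $q(\xi)$. Let $Y$ be a domain in neither $F_i$ nor $F_i'$. By (S1), $d_Y(x,e_i)\le C$. Since $h(e_i)$ is bounded in terms of $\ell$, \eqref{leave} bounds $d_Y(e_i,a(\xi))$ in terms of $\ell$. By (M5) and (M1), $a(\xi)$ is then within bounded distance of a marking containing the ovals of the $i$-th reflection. The marking graph has bounded valence, so there are boundedly many possibilities for the set of ovals.

Once the ovals are fixed, every projection of $e_i$ is determined up to bounded error: by $x_*$ on the domains in the two halves, and by $a(\xi)$ on all others. By (M1) there are boundedly many possibilities for $e_i$, and hence for $i$. Lastly, $d_S(x,e_i)\le C$ gives $(e_i|\xi)\ge r-C$. If $r-r(s)$ is large, $\xi$ is therefore within $s/4$ of $\beta(e_i)$, which lies in $N(\supp u;s/4)$. This proves the claim.

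By (1), $\delta v_i(P\sigma)=v_i(\partial P_i\sigma)=-v_i(P_i\partial\sigma)$. Therefore
\[
u=\delta\Big(v_0+\sum_iv_i\circ P_i\Big)\quad\text{on }\sR .
\]
By (2) and (3), this primitive is bounded independently of $u$ and $s$ and is supported in $N(\supp u;s)$. Since $r+\Lambda-r(s)$ is a constant, $Z$ has property $P_{n-1}$.

Lemma \ref{criterion} now gives $\cdim Z\le n-2$, and Theorem \ref{known}(1) gives $\as X\le n-1$.
\end{proof}

\section{Curve graph}

We return to an arbitrary $S=S_{g,p}$ with $3g-3+p>1$. Lower bounds for $\dim\EL(S)$ go back to Gabai \cite{Gabai}, and a version of the second inequality below for compact subsets of the boundary is in \cite{Kop}. We include short proofs.

\begin{prop}\label{lower}
$3g-3+p\le\dim Z+1\le\as X$.
\end{prop}

\begin{proof}
Give $S$ a complete finite-area hyperbolic metric with an orientation-reversing isometric involution $\iota$ whose fixed set is nonempty. We first show that $\iota$ acts freely on $Z=\EL(S)$. An ending lamination crosses the fixed geodesics. If it were invariant, each crossing would be orthogonal, since a leaf cannot cross its mirror image. By minimality some leaf crosses twice. The segment between two crossings and its mirror image would then form a closed leaf, which is impossible.

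Put $m=3g-4+p$. By Theorem \ref{known}(3) there is a map $S^m\to Z$ that is equivariant for the antipodal map and $\iota$. Let $Z_0$ be its image. If $\dim Z<m$, then the compact space $Z_0/\iota$ has dimension less than $m$, so its double cover is classified by a map to $\mathbb{RP}^{m-1}$. This gives an odd map $S^m\to S^{m-1}$, contrary to the Borsuk--Ulam theorem. So $\dim Z\ge m$.

Now let $d=\as X$. For a fixed $C$, choose a $(1,C)$-quasi-geodesic ray $\gamma_\xi$ from $o$ to each $\xi\in Z$. Fix a uniformly bounded cover of $X$ with multiplicity at most $d+1$ and large Lebesgue number. Pull it back to $Z\times[0,1]$ by the map $(\xi,t)\mapsto\gamma_\xi(R+Rt)$. The resulting cover has a positive Lebesgue number, so the interiors of its members also cover. Its mesh tends to zero as $R\to\infty$. We thus get a sequence of open covers of multiplicity at most $d+1$, each refining the previous one, with mesh tending to zero. By Vop\v{e}nka's theorem \cite[Section 4.2]{En}, $\dim(Z\times[0,1])\le d$. By Morita's theorem \cite{Mor}, $\dim(Z\times[0,1])=\dim Z+1$.
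\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lower}, only the last inequality remains. For $g=0$ it is Theorem \ref{known}(2). The curve graphs of $S_{1,2}$ and $S_{2,0}$ are isomorphic to those of $S_{0,5}$ and $S_{0,6}$ \cite{Luo}, so their asymptotic dimensions are at most $2$ and $3$. For $g\ge3$, Theorem \ref{closed} gives $\as X(S_{g,0})\le4g-6$. All other cases follow by induction on $p$ from Theorem \ref{puncture}.
\end{proof}

Corollary \ref{exact} is immediate, and Corollary \ref{belowvcd} follows by comparison with Harer's formula.

\section{Some open problems}

\begin{question}
What is $\as X(S_{g,0})$ for $g\ge4$? In particular, is $\as X(S_{4,0})$ equal to $9$ or to $10$?
\end{question}

If the answer for some genus is $3g-3$, then Theorem \ref{puncture} extends Corollary \ref{exact} to that genus and all $p$. Section 6 disposes of the generators of $\St$. To lower the bound again by this method one would have to dispose of the relations among them. The first test is the difference of the two primitives that Lemma \ref{halftree} assigns to one chain, using its two reflections. We do not know whether this cocycle has a primitive with bounded image in $X(S)$.

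\begin{question}
Is $\as X(S)=\dim\EL(S)+1$ in every genus?
\end{question}

\begin{question}
For $g\le3$, is $\EL(S_{g,p})$ the N\"obeling space of dimension $3g-4+p$?
\end{question}

Hensel and Przytycki \cite{HP} conjectured that all ending lamination spaces are N\"obeling spaces, and Gabai proved this for $g=0$. By Corollary \ref{exact}, for $g\le3$ the dimension is the one that matches the connectivity and local connectivity established in \cite{Gabai}.

\end{document}
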